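\documentclass[12pt]{article}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\ev}{\mathrm{ev}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The Cohomological Crepant Resolution Conjecture for Abelian Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Ruan's cohomological crepant resolution conjecture for every
quasi-projective Gorenstein orbifold with abelian local groups and each of its
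projective crepant resolutions. We continue the quantum corrected cup product of
the resolution to a point where all quantum parameters are roots of unity, and
identify it there with the Chen-Ruan product. This applies to the full cohomology
of Calabi-Yau hypersurfaces and complete intersections in toric varieties.
\end{abstract}

\tableofcontents

\section{Introduction}

A Gorenstein orbifold and a crepant resolution of it are expected to carry the same
stringy invariants. Their cohomology groups do agree, once the twisted sectors of
the orbifold are counted. Their cohomology rings usually do not.

Ruan [26] proposed that the difference is accounted for by the rational curves which
the resolution contracts. Their Gromov-Witten invariants deform the cup product to
a power series. The \emph{cohomological crepant resolution conjecture} predicts that
this series can be continued analytically to a point where the variables are roots
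of unity, and that the resulting ring is the orbifold cohomology ring of Chen and
Ruan [8]. In [26] all the variables were set equal to $-1$. Other roots of unity are
needed already for $A_2$ singularities [24], and we use the corrected form of the
conjecture found in [4] and [12].

The conjecture is known for Hilbert schemes of points on simply connected surfaces
[14], [23], for transversal $A_1$ singularities and a class of transversal $A_2$
singularities [24], and for several weighted projective spaces [4], [11]. The closest
general result is due to Coates, Iritani and Jiang [10]. They identify the quantum
connections of toric orbifolds related by a crepant wall crossing, and do the same for
the ambient part of the cohomology of toric complete intersections. Two difficulties
are left after their work. The product of the resolution might have a pole at the
orbifold point; in [12] this is excluded by a hypothesis. Moreover a general orbifold
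has no torus action, and its twisted sectors carry classes that come from no toric
variety.

In this paper we prove the conjecture for all orbifolds with abelian local groups, in
every dimension. We make no assumption on the canonical class, the normal bundles or
the monodromy of the singular strata, and we do not need the hard Lefschetz condition.
The poles are avoided by choosing the path of continuation with the help of Andr\'e's
theorem on monodromy groups [2]. The passage from local to global rests on a splitting
principle, which replaces an abelian orbifold by a toroidal one without losing any
cohomology. We do not treat nonabelian local groups.

Section 2 states the conjecture. Section 3 collects the results on toric varieties and
Hodge theory that we quote. In section 4 we solve the local problem, for all the
singularities of the orbifold at once. In section 5 we globalise the solution, state
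the main theorem with its corollaries, and work out an example.

\section{Orbifolds and Their Resolutions}

\subsection{Orbifold Cohomology}

Cohomology is taken with complex coefficients.

\medskip\noindent\textbf{Definition}: An \emph{abelian Gorenstein orbifold} is a complex
quasi-projective variety $X$ which near each point $x$ is analytically isomorphic to
$\cc^n/G_x$, where $G_x\subset SL(n,\cc)$ is finite and abelian.

\medskip
When we speak of bundles, Gysin maps or transversality, we regard $X$ as a smooth
Deligne-Mumford stack. The \emph{sectors} $X_{(g)}$ are the connected components of the
space of pairs $(x,g)$ with $g\in G_x$. If $g$ has eigenvalues $e^{2\pi i v_l}$ with
$0\le v_l<1$, we call $(v_l)$ its \emph{weight vector} and $\iota_{(g)}=\sum v_l$ its
\emph{age}. Elements and sectors of age one are \emph{junior}. We put
\[
H^*_{orb}(X)=\bigoplus H^{*-2\iota_{(g)}}(X_{(g)}).
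\]
Consider the space of triples $(x,g,g')$, with its maps $p_1,p_2,p_3$ to the sectors of
$g$, $g'$ and $gg'$. Let $v,w$ be the weight vectors of $g,g'$ in a common eigenbasis.
The eigenlines with $v_l+w_l>1$ span a vector bundle $Ob$ on this space. The Chen-Ruan
product is
\begin{equation}\label{cr}
\alpha\cdot\beta=p_{3*}\big(p_1^*\alpha\cup p_2^*\beta\cup c_{top}(Ob)\big).
\end{equation}
See [8], and [5], [7] for this form of the obstruction bundle.

\subsection{Quantum Corrected Cohomology}

Let $\pi:Y\to X$ be a crepant resolution which is a projective morphism. Let $E_j$,
$j\in J$, be its prime exceptional divisors. Since $X$ is $\qq$-factorial, the numerical
class of a contracted curve is determined by its degrees $d=(d_j)$ on the $E_j$. For the
same reason we can fix integers $h=(h_j)$ such that $\sum h_jE_j$ is $\pi$-ample.

Let $M_d$ be the space of three-pointed genus zero stable maps of degree $d$ into the
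fibres of $\pi$. Its evaluation maps are proper. For $t\in\cc^J$ we put $q^d=e^{t\cdot d}$ and
\begin{equation}\label{qc}
\alpha *_t\beta=\sum_d q^d\,\ev_{3*}\big((\ev_1^*\alpha\cup \ev_2^*\beta)\cap[M_d]^{vir}\big).
\end{equation}
The term $d=0$ is the cup product. The product is graded because $\pi$ is crepant.

\medskip\noindent\textbf{Conjecture} (Ruan): \emph{The series (\ref{qc}) converges near
$t=h\log\epsilon$ for small $\epsilon>0$. It can be continued analytically along some path
to a point $t^0\in(2\pi i\qq)^J$ at which $(H^*(Y),*_{t^0})$ is isomorphic to
$H^*_{orb}(X)$ as a graded ring.}

\medskip
We shall also use (\ref{qc}) for a representable projective morphism
$\pi:\mathcal Y\to\mathcal X$ of algebraic stacks with $\mathcal Y$ smooth. A genus zero curve
has $H^0(\mathcal O)=\cc$ and $H^1(\mathcal O)=0$. Hence the stable maps into fibres form an
open substack of the stack of all maps to $\mathcal Y$, and they carry a virtual class in
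Borel-Moore homology [20]. For a closed subset $C$ of $\mathcal X$, let $H^*_C(\mathcal Y)$
denote cohomology with supports in $\pi^{-1}(C)$. The following hold term by term.

\medskip\noindent
(Q1) Formula (\ref{qc}) defines products
$H^*_C(\mathcal Y)\times H^*_{C'}(\mathcal Y)\to H^*_{C\cap C'}(\mathcal Y)$, which are
linear over $H^*(C)$ and $H^*(C')$. Indeed, the three maps $\pi\circ\ev_l$ coincide.

\medskip\noindent
(Q2) These products commute with pull-back along a smooth morphism
$\mathcal X'\to\mathcal X$. Indeed, the moduli spaces for $\mathcal X'$ are obtained by base
change. The relative tangent bundle is trivial on each contracted curve, so it contributes no
obstructions, and the virtual class is the smooth pull-back.

\medskip
Over an analytic open subset of the base we use the restricted virtual classes. Base change
for the invariants of contracted curves is used in a similar way for flops in [22].

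\section{Facts from Toric Geometry and Hodge Theory}

From now on $X$, $Y$ and $h$ are fixed.

\subsection{The Local Models}

Write a neighbourhood of $x\in X$ as the product of $\cc^k/G_x$ and a smooth factor, with $G_x$
diagonal. We allow trivial summands to be added to $\cc^k$. Let $\sigma=\rr^k_{\ge0}$, and let
$N_\sigma$ be the lattice generated by the unit vectors $e_1,\dots,e_k$ and the weight vectors
of $G_x$. Then $\cc^k/G_x$ is the toric variety $Z_\sigma$, with torus $T_\sigma$. The
\emph{height} $|c|=\sum c_l$ is integral on $N_\sigma$. The set $A$ of lattice points of
$\sigma$ of height one consists of the $e_l$ and the weight vectors of the junior elements.

The crepant exceptional divisors over the local model are the toric divisors of the junior
points. It follows that the $E_j$ correspond to the junior sectors of $X$. So each junior
$v\in A$ has a \emph{label} $j(v)\in J$. Different points of $A$ may have the same label. We
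call $\sigma$, with its lattice and labels, a \emph{cone of $X$}. Its faces are again cones of $X$.

We have $Y=\mathrm{Proj}\bigoplus_m\pi_*\mathcal O(m\sum h_jE_j)$, and in the local model these
sheaves are monomial ideals. Hence $Y$ is locally the product of a smooth factor and a toric
resolution $Y_\sigma\to Z_\sigma$.The fan of $Y_\sigma$ is unimodular and its rays are generated by $A$. The function with values $0$ at $e_l$ and
$h_{j(v)}$ at junior $v$ is strictly convex on this fan. In particular $A$ generates the
semigroup $\sigma\cap N_\sigma$.

Let $R_\sigma=\cc[\sigma\cap N_\sigma]$, with basis $y^c$ graded by height. Let $F_p$ be the span
of the $y^c$ with $|c|\le p$. Let $H_\sigma=H^*_{T_\sigma}(Y_\sigma)$, and write $H_\sigma^p$ for
the part of cohomological degree $2p$. This is the Stanley-Reisner ring on the divisor classes
$D_v$, $v\in A$. It has a basis $D^c=\prod D_v^{n_v}$, where $c=\sum n_vv$ runs over
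$\sigma\cap N_\sigma$ and is written in the cone of the subdivision that contains it. Thus
\begin{equation}\label{dim}
\dim F_p=\dim H_\sigma^{\le p}.
\end{equation}
The equivariant parameters are $\lambda_l=\sum_{v\in A} v_lD_v$. The ring $H_\sigma$ is free over
$\cc[\lambda]$. The quotient $\bar H_\sigma=H_\sigma/(\lambda)$ is the cohomology of the central
fibre of $Y_\sigma\to Z_\sigma$. For a face $\tau$, the restrictions $R_\sigma\to R_\tau$ and
$H_\sigma\to H_\tau$ kill the basis elements with $c\notin\tau$.

\subsection{The Mirror Theorem}

Take variables $x_v$, $v\in A$. Following [6] and [28], define a linear map $I$ from $R_\sigma$ to
the completion $\hat H_\sigma=\prod_pH^p_\sigma$ by
\begin{equation}\label{I}
I(y^c)=\sum_{\substack{\ell\in\zz^A\\ \sum \ell_vv=-c}}\ \prod_{v\in A}
x_v^{D_v+\ell_v}\,\frac{\Gamma(1+D_v)}{\Gamma(1+D_v+\ell_v)}.
\end{equation}
Termwise differentiation gives
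\begin{equation}\label{gkz}
\frac{\partial}{\partial x_v}I(y^c)=I(y^{c+v}),\qquad
\lambda_lI(y^c)=I(c_ly^c+f_ly^c),
\end{equation}
where $f=\sum_v x_vy^v$ and $f_l=\sum_v v_lx_vy^v$.

The map $I$ commutes with restriction to a face $\tau$. To see this, set $D_v=0$ for $v\notin\tau$.
Only the terms with $\ell_v\ge0$ for these $v$ survive. Applying a supporting functional of $\tau$ to
$\sum\ell_vv=-c$ then shows that $c\in\tau$ and that these $\ell_v$ vanish.

We have $I(1)\equiv1+\theta$ modulo $\hat H^{>1}_\sigma$, where
\begin{equation}\label{mm}
\theta=\sum_{v\in A}t_vD_v,\qquad
t_v=\log x_v+\Big[\log\Big(1+\sum_{w\ne v}\frac{x_w}{x_v}y^{w-v}\Big)\Big]_0 .
\end{equation}
The bracket denotes the constant term in $y$. We quote the equivariant mirror theorem [16], [9],
with the loop parameter $z$ set equal to $1$. For the convergence see [10].

\begin{lemma}\label{mirror}
Suppose that $x^\ell$ is sufficiently small for all nonzero effective curve classes
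$\ell\in\zz^A$ of $Y_\sigma$. Then, in each degree, the series $I$ and the equivariant small
quantum product $*$ at $\theta$ converge, and $I(1)=S(\theta)1$. Here $S(\theta)$ is Givental's
operator on $\hat H_\sigma$. It satisfies $\partial_\xi S=S\circ(\xi*)$ for $\xi\in H^1_\sigma$,
and $S-\mathrm{id}$ strictly raises degrees.
\end{lemma}

The last property is a dimension count, using $c_1(Y_\sigma)=0$.

We specialise the variables of all the cones by putting
\[
x_{e_l}=1,\qquad x_v=a_{j(v)}\ \text{ for junior } v,\qquad a\in\cc^J .
\]
Then $t_{e_l}=0$. For the weight vector $v$ of a junior element $g$, the function $t_v(a)$ depends
only on $j(v)$. Indeed, only the $w$ in the smallest face containing $v$ contribute to (\ref{mm}).
These are the $e_l$ with $v_l\neq0$ and the weight vectors of the junior elements that fix the
fixed locus of $g$ pointwise. Up to a permutation of coordinates, this labelled configuration is
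locally constant along the connected sector of $g$. So we obtain a single map $a\mapsto t(a)\in\cc^J$.
The product in lemma \ref{mirror} is $*_{t(a)}$ for the morphism
$[Y_\sigma/T_\sigma]\to[Z_\sigma/T_\sigma]$.

By strict convexity, lemma \ref{mirror} applies when $|a_j\epsilon^{-h_j}-1|<1/2$ for all $j$ and
$\epsilon$ is small. We call this the \emph{large radius region}.

\subsection{Hodge Filtration and Monodromy}

Fix a finite collection of cones of $X$, closed under taking faces, in which every label occurs.
Let $B\subset\cc^J$ be the set of $a$ such that, for each of these cones, $f_1,\dots,f_k$ is a system
of parameters of $R_\sigma$. Equivalently, each $f$ is nondegenerate for its Newton simplex [3]. The
set $B$ is Zariski open. It contains $0$, where $f_l=y^{e_l}$.

On $\M_\sigma=\mathcal O_B\otimes R_\sigma$ consider the commuting operators
\[
\lambda_l:y^c\mapsto c_ly^c+f_ly^c,\qquad
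\nabla_j=\frac{\partial}{\partial a_j}+\sum_{j(v)=j}y^v .
\]
The ring $R_\sigma$ is Cohen-Macaulay. So, locally on $B$, the module $\M_\sigma$ is finite and free
over $\mathcal O_B[f_1,\dots,f_k]$ with a homogeneous basis. The same elements form a basis over
$\mathcal O_B[\lambda]$, since $f_l$ is the leading term of $\lambda_l$. Therefore each
$\M_\sigma/(\lambda)^{p+1}\M_\sigma$ is a vector bundle with a flat connection. Put
$\V_\sigma=\M_\sigma/(\lambda)\M_\sigma$, and let $\bar F_p$ be the image of $F_p$ in it.

Let $\TT=\mathrm{Hom}(N_\sigma,\cc^*)$, on which $\cc^*$ acts through the height. We need two known
results. The first is due to Batyrev [3] and Stienstra [28]; see also [21], and [27] for admissibility.

\begin{lemma}\label{bs}
Let $k\ge2$. The flat bundle $\V_\sigma$ is isomorphic to the Gauss-Manin bundle with fibres
$H^{k-1}(\TT/\cc^*,\{f=0\})$, and $\bar F_p$ corresponds to the step $F^{k-1-p}$ of the Hodge
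filtration. In particular $\V_\sigma$ underlies an admissible graded-polarisable variation of integral
mixed Hodge structure.
\end{lemma}

For $k\le1$ the bundle $\V_\sigma$ is trivial of rank one. The second result follows from Andr\'e's
theorem that the connected monodromy group is normal in the generic Mumford-Tate group, together with
the theorem of the fixed part [2]; see [15] for the resulting description of period maps.

\begin{lemma}\label{andre}
Consider an admissible graded-polarisable variation of integral mixed Hodge structure on a smooth
connected quasi-projective variety with base point $b$. Let $\mathbf M$ be the complex Zariski closure
of its monodromy group. The Hodge filtration at any point, transported to $b$ along any path, lies in
the $\mathbf M$-orbit of the Hodge filtration at $b$.
\end{lemma}

\section{Continuation to the Orbifold Point}

\subsection{Good Points}

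Choose $b\in B$ in the large radius region, and let $\tB$ be the universal cover of $B$ based at $b$.
By (\ref{gkz}), $I$ induces horizontal maps from $\M_\sigma/(\lambda)^{p+1}\M_\sigma$ to the trivial
bundle with fibre $H_\sigma/H_\sigma^{>p}$. Hence $I$ extends holomorphically to $\tB$, and so does
$t$. The relations (\ref{gkz}), read as horizontality and $\lambda$-linearity, persist. So does the
compatibility with faces. Let $\bar I:\V_\sigma\to\bar H_\sigma$ be the reduction of $I$ modulo $\lambda$.

\medskip\noindent\textbf{Definition}: A point of $\tB$ is \emph{good} if
$\bar I(\bar F_p)+\bar H_\sigma^{>p}=\bar H_\sigma$ for all $p$ and all $\sigma$ in our collection.

\medskip
These are finitely many rank conditions, since $\bar H_\sigma$ has finite dimension. At a good point the map
\begin{equation}\label{opp}
I:F_p\longrightarrow \hat H_\sigma/\hat H_\sigma^{>p}
\end{equation}
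is bijective for every $p$. For if it is onto for $p-1$, then its image for $p$ contains the ideal
$(\lambda)$, because $\lambda_lF_{p-1}\subset F_p$. It is onto modulo this ideal by definition. So it is
onto, and we conclude by (\ref{dim}).

Now let $r\in R_\sigma$ be homogeneous of height $p$. There is a unique $r'\in F_{p-1}$ with
$I(r-r')\in\hat H_\sigma^{\ge p}$. Define $\Phi_\sigma(r)$ to be the component of $I(r-r')$ in
$H_\sigma^p$. This is the usual recovery of a product from a pair of opposite filtrations, as in [11].
By (\ref{opp}) and (\ref{gkz}), $\Phi_\sigma:R_\sigma\to H_\sigma$ is a graded linear isomorphism with
\begin{equation}\label{lin}
\Phi_\sigma(f_lr)=\lambda_l\Phi_\sigma(r).
\end{equation}
It varies holomorphically with the good point. By the uniqueness of $r'$, it commutes with restriction to
faces and with isomorphisms of cones that preserve lattices and labels.

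\begin{lemma}\label{large}
If $\epsilon$ is small, the points near $b$ are good, and at these points $\Phi_\sigma$ is a ring
isomorphism from $R_\sigma$ to $(H_\sigma,*_{t(a)})$.
\end{lemma}

\noindent\textbf{Proof} Before specialising the variables, put $\xi_v=\partial\theta/\partial x_v$.
Write a lattice point $c\in\sigma$ as $v^1+\dots+v^p$ with $v^i\in A$. Differentiating $I(1)=S(\theta)1$ gives
\[
I(y^c)=S(\theta)P(y^c),\qquad
P(y^c)=\Big(\frac{\partial}{\partial x_{v^1}}+\xi_{v^1}*\Big)\cdots
\Big(\frac{\partial}{\partial x_{v^p}}+\xi_{v^p}*\Big)1 .
\]
Thus $P=S^{-1}I$ maps $F_p$ into $H_\sigma^{\le p}$. Its associated graded map sends $y^c$ to
$\xi_{v^1}*\cdots*\xi_{v^p}$, and so is a ring homomorphism.

As $\epsilon\to0$, the class $x_v\xi_v$ tends to $D_v$ and $*$ tends to the cup product. Hence for small
$\epsilon$ this homomorphism is onto in degrees $p\le k$. Since $S-\mathrm{id}$ raises degrees, the point
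is good. Then $P:F_p\to H_\sigma^{\le p}$ is bijective for every $p$, and the condition on $r'$ says that
$P(r-r')\in H^p_\sigma$. So $\Phi_\sigma$ is the associated graded map of $P$. \hfill$\Box$

\subsection{The Choice of Path}

\begin{lemma}\label{good}
Some point of $\tB$ lying over $0$ is good.
\end{lemma}

\noindent\textbf{Proof} By lemma \ref{bs} we may apply lemma \ref{andre} to $\bigoplus_\sigma\V_\sigma$.
Choose a path from $0$ to $b$, and let $F^\circ$ be the filtration $\bar F_\bullet$ at $0$ transported along
it. Let $\Omega$ be the set of $g\in\mathbf M$ such that, in every summand and for every $p$,
\[
\bar I_b(gF^\circ_p)+\bar H_\sigma^{>p}=\bar H_\sigma .
\]
The set $\Omega$ is Zariski open. By lemma \ref{andre} some $g\in\mathbf M$ carries $F^\circ$ to the
filtration at $b$, and this $g$ lies in $\Omega$ by lemma \ref{large}. The monodromy group is Zariski dense
in $\mathbf M$, so it meets $\Omega$. We compose our path with a loop whose monodromy lies in $\Omega$. Since
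$\bar I$ is horizontal, the new path determines a good point over $0$. \hfill$\Box$

\medskip
The map $t:\tB\to\cc^J$ is a local isomorphism at each good point. Indeed, suppose its differential kills a
vector $\dot a$. By (\ref{gkz}), $I(\sum_v\dot a_{j(v)}y^v)$ vanishes modulo $\hat H_\sigma^{>1}$, where the sum
is over the junior points. Then (\ref{opp}) gives $\dot a_{j(v)}=0$, and every label occurs in some cone.

\subsection{Roots of Unity}

We express the mirror map as a period. This is close to its interpretation as a regulator in [13].

\begin{lemma}\label{roots}
At every point of $\tB$ lying over $0$ we have $t\in(2\pi i\qq)^J$.
\end{lemma}

\noindent\textbf{Proof} Fix a cone $\sigma$ containing a junior point. Put $U_a=\{f=1\}\subset\TT$. For
$a\in B$ the polynomial $f-1$ is nondegenerate; on the faces through the origin this follows from Euler's
identity. So the pairs $(\TT,U_a)$ form a locally trivial family over $B$.

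Let $\omega'$ be the wedge of the forms $d\log y^m$, where $m$ runs over a basis of the height zero
sublattice. The form $\omega=d\log y^v\wedge\omega'$ is the same for all $v\in A$. Its periods over classes in
$H_k(\TT,U_a;\zz)$ are holomorphic functions on $\tB$.

Let $K\subset\TT$ be the compact torus, and let $K_v\subset K$ be the kernel of $y^v$, oriented so that
$\int_{K_v}\omega'=(2\pi i)^{k-1}$. Suppose first that $a$ is near $b$. By strict convexity there is a translate
$K'_v$ of $K_v$ on which
\[
x_vy^v=1,\qquad \sum_{w\ne v}|x_wy^w|<1 .
\]
Translate $K_v$ to $K'_v$ along a path, and then apply the homotopy $y\mapsto f(y)^{-s}\cdot y$, $0\le s\le1$.
The final cycle lies in $U_a$. Let $C_v$ be the chain swept out. Up to the factor $-(2\pi i)^{k-1}$, the
integral of $\omega$ over the first stage is a value of $\log x_v$, and over the second it is the mean of
$\log f$ on $K'_v$. This mean is the constant term in (\ref{mm}). Hence
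\[
\int_{C_v}\omega\in-(2\pi i)^{k-1}t_v+(2\pi i)^k\zz .
\]

Take an integral relation $\sum\ell_vv=0$. Up to a common sign, $K_v$ is Poincar\'e dual to
$v\in H^1(K,\zz)$. So $\sum\ell_vK_v$ bounds a chain $C$ in $K$. We may take $C$ to be simplicial for a linear
triangulation with rational vertices, and then $\int_C\omega\in(2\pi i)^k\qq$. The chain $C+\sum\ell_vC_v$ is a
relative cycle for $(\TT,U_a)$. Therefore $(2\pi i)^{k-1}\sum\ell_vt_v$ differs from a period of $\omega$ by a
constant in $(2\pi i)^k\qq$. This remains true on all of $\tB$.

At $a=0$, the isogeny $z_l=y^{e_l}$ maps $(\TT,U_0)$ to $((\cc^*)^k,L)$, where $L=\{\sum z_l=1\}$. The form
$\omega$ is a rational multiple of the pull-back of $\bigwedge d\log z_l$. The cohomology of the arrangement
complement $L$ is generated by the $d\log z_l$, so $H_{k-1}(L)\to H_{k-1}((\cc^*)^k)$ is injective. Hence
$H_k((\cc^*)^k,L;\qq)$ is spanned by the compact torus, and all periods of $\omega$ at $a=0$ lie in $(2\pi i)^k\qq$.

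Finally, use the relation which expresses a multiple of a junior $v$ in terms of the $e_l$. Since $t_{e_l}=0$, we
get $t_v\in2\pi i\qq$. \hfill$\Box$

\medskip
The good points form the complement of a proper analytic subset of $\tB$. So we can join $b$ to the point of lemma
\ref{good} through good points. Let $\gamma$ be the image of this path under $t$. By lemma \ref{large}, transporting
the product of $R_\sigma$ by $\Phi_\sigma$ continues $*_t$ along $\gamma$. At the end point $f_l=y^{e_l}$. Together with
(\ref{lin}) and lemma \ref{roots}, this gives our local result.

\begin{theorem}\label{local}
Take a finite collection of cones of $X$, closed under faces, in which every label occurs. There is one path $\gamma$,
ending at a point $t^0\in(2\pi i\qq)^J$, along which the products $*_t$ on all the $H_\sigma$ continue analytically.
There are graded ring isomorphisms
\[
\Phi_\sigma:R_\sigma\to(H_\sigma,*_{t^0}),\qquad \Phi_\sigma(y^{e_l}r)=\lambda_l\Phi_\sigma(r),
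\]
which commute with restriction to faces and with isomorphisms of labelled cones.
\end{theorem}

\section{Orbifold Cohomology Rings}

\subsection{Toroidal Orbifolds}

\textbf{Definition}: An abelian orbifold is \emph{toroidal} if it is given with a divisor whose components are smooth
suborbifolds meeting transversally, such that each local group acts trivially on the intersection of the components
through its point.

\medskip
Suppose that $X'\to X$ is a smooth surjective morphism and that $X'$ is toroidal. Let $\tX\subset X'$ be an analytic
open subset, and put $\tY=\tX\times_XY$. We compare the two rings over $\tX$.

The connected strata of $X'$ define a finite complex $\Sigma$ of cones of $X$ [19]. We apply theorem \ref{local} to these
cones. Gluing the stacks $[Z_\sigma/T_\sigma]$ along the open substacks given by their faces produces the \emph{Artin fan}
$\A$, and there is a smooth morphism $\eta:X'\to\A$ [1]. Gluing the stacks $[Y_\sigma/T_\sigma]$ produces a smooth stack
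$\A'$, projective over $\A$. By the description of $Y$ as a Proj in section 3.1,
\[
X'\times_XY=X'\times_\A\A' .
\]
Each cone $\tau$ gives a closed stratum $\A_\tau\subset\A$. Put $X_\tau=\eta^{-1}(\A_\tau)\cap\tX$. Each ray $e_l$ gives a
$\qq$-Cartier divisor. Its class $\delta_l$, taken with supports in that divisor, restricts to $\lambda_l$ on the cones
containing $e_l$.

The stack $\A'$ is stratified by classifying stacks of tori. These have only even cohomology, so all the Gysin sequences are
short exact. It follows that the classes $D^c$, one for each lattice point $c$ of $\Sigma$, form a basis of $H^*(\A')$. It also
follows that, for closed $C\subset\A$, those $D^c$ whose stratum lies over $C$ form a basis of $H^*_C(\A')$. We record two
consequences.

\medskip\noindent
(a) A class in $H^*(\A')$ is the same as a family of classes in the $H_\sigma$ compatible with restriction to faces.

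\medskip\noindent
(b) $H^*_C(\A')$ is the subspace of classes which vanish over the complement of $C$.

\medskip
A \emph{box point} is a lattice point $v$ of $\Sigma$ all of whose coordinates lie in $[0,1)$. Let $\tau(v)$ be the smallest cone
containing it. In a simplicial toric variety the sectors are the orbit closures of the cones $\tau(v)$, one for each box point,
with ages $|v|$; this is due to Poddar [25]. The statement is local along the strata, so it gives
\[
H^*_{orb}(\tX)=\bigoplus_vH^{*-2|v|}(X_{\tau(v)})\,\mathbf 1_v .
\]

Let $v,w$ be box points. The intersection $\A_{\tau(v)}\cap\A_{\tau(w)}$ is the disjoint union of the $\A_\rho$, where $\rho$ runs
over the cones spanned by faces equal to $\tau(v)$ and $\tau(w)$. In such a cone write
\[
v+w=u+\sum_{v_l+w_l\ge1}e_l ,
\]
where $u=u(\rho)$ is a box point. Inside $X_{\tau(u)}$, the stratum $X_\rho$ is locally cut out by the divisors with $v_l+w_l=1$.
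Let $i_\rho$ be its inclusion. Then (\ref{cr}) reads
\begin{equation}\label{crt}
\alpha\mathbf 1_v\cdot\beta\mathbf 1_w=
\sum_\rho i_{\rho*}\Big(\alpha\beta\prod_{v_l+w_l>1}\delta_l\Big)\mathbf 1_u .
\end{equation}

For a box point $v$, consider the family equal to $\Phi_\sigma(y^v)$ when $v\in\sigma$ and to zero otherwise. By theorem
\ref{local}, (a) and (b), it defines a class
\[
\phi_v\in H^{2|v|}_{\A_{\tau(v)}}(\A').
\]
We define a graded map $\Phi:H^*_{orb}(\tX)\to H^*(\tY)$ by
\[
\Phi(\alpha\mathbf 1_v)=\pi^*\alpha\cup\eta^*\phi_v .
\]
This makes sense although $\alpha$ is defined only on $X_{\tau(v)}$, because $\eta^*\phi_v$ has supports over that set.

\begin{lemma}\label{bij}
The map $\Phi$ is bijective.
\end{lemma}

\noindent\textbf{Proof} The classes $\eta^*\phi_v$ amount to a morphism
\[
\bigoplus_v\cc_{X_{\tau(v)}}[-2|v|]\longrightarrow R\pi_*\cc_{\tY}
\]
in the derived category of $\tX$, and $\Phi$ is the induced map on cohomology. At a point of the open stratum of $\sigma$, the stalk
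of the target is $\bar H_\sigma$. The generators of the stalk of the source map to the reductions of the $\Phi_\sigma(y^v)$, for the
box points $v$ of $\sigma$. These $y^v$ form a basis of $R_\sigma/(y^{e_1},\dots,y^{e_k})$, which $\Phi_\sigma$ maps isomorphically
onto $\bar H_\sigma$. So the morphism is an isomorphism on all stalks. \hfill$\Box$

\medskip
By (Q1) and (Q2) we have, term by term,
\begin{equation}\label{key}
\Phi(\alpha\mathbf 1_v)*_t\Phi(\beta\mathbf 1_w)=\pi^*(\alpha\beta)\cup\eta^*(\phi_v*_t\phi_w).
\end{equation}
Here $\phi_v$ and $\phi_w$ are fixed classes, and only the product depends on $t$. The series $\phi_v*_t\phi_w$ has coefficients in
the finite dimensional space of classes of degree $2|v|+2|w|$ supported over $\A_{\tau(v)}\cap\A_{\tau(w)}$. By (a) and (b) this is a
subspace of $\bigoplus_\sigma H_\sigma$. So theorem \ref{local} shows that the series converges and continues along $\gamma$ inside this
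subspace. By (\ref{key}) and lemma \ref{bij}, the product of any two classes on $\tY$ does likewise, inside a finite dimensional space.

At the end of $\gamma$ we claim that
\begin{equation}\label{rel}
\phi_v*_{t^0}\phi_w=\sum_\rho\Big(\phi_u\prod_{v_l+w_l\ge1}\delta_l\Big)_\rho .
\end{equation}
The class in brackets is supported over a disjoint union of closed strata, one of which is $\A_\rho$, and the subscript picks out that
component. It is enough to check (\ref{rel}) in each $H_\sigma$. If $\sigma$ does not contain both $v$ and $w$, both sides vanish.
Otherwise exactly one $\rho$ is a face of $\sigma$, and (\ref{rel}) is the image under $\Phi_\sigma$ of the identity
$y^vy^w=y^u\prod_{v_l+w_l\ge1}y^{e_l}$.

The Gysin map $i_{\rho*}$ is multiplication by the Thom class $(\prod_{v_l+w_l=1}\delta_l)_\rho$. So substituting (\ref{rel}) in
(\ref{key}) gives precisely the image of (\ref{crt}) under $\Phi$. Finally, an automorphism of $X'$ over $X$ which preserves the divisor
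acts on $\Sigma$ preserving labels, and hence permutes the $\phi_v$ as it permutes the box points. We have reached the following conclusion.

\begin{theorem}\label{tor}
The product $*_t$ on $H^*(\tY)$ continues along $\gamma$, and $\Phi$ is a graded ring isomorphism from $H^*_{orb}(\tX)$ to
$(H^*(\tY),*_{t^0})$. It commutes with the automorphisms of $X'$ over $X$ that preserve $\tX$ and the divisor.
\end{theorem}

\subsection{A Splitting Principle}

An abelian orbifold need not be toroidal. The normal bundles of its strata need not split, and monodromy may permute the elements of a
local group. We now construct a suitable $\tX$ for every $X$.

We use the Vietoris-Begle theorem for submersions [18, section 3.3]. If a map is, locally on the source, the projection from a product with
a manifold, and its fibres have the cohomology of a point, then it induces an isomorphism on cohomology. The same is true after base change.

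By Jouanolou's device [17] there is an affine space bundle over $X$ with affine total space. We first pass to it. So assume that $X$ is affine,
of dimension $n$. Taking global sections is now exact on coherent orbifold sheaves. Therefore we can choose finite dimensional spaces
\[
V\subset H^0(\mathrm{End}\,TX),\qquad W\subset H^0(TX)
\]
with the following properties at every point $x$. The space $V$ maps onto the $G_x$-equivariant endomorphisms of $T_xX$. The space $W$ maps onto
the $G_x$-invariant $1$-jets of vector fields. For $V$ we take the span of module generators over $\mathcal O(X)$. For $W$ we take the span of
module generators and of their products with algebra generators of $\mathcal O(X)$.

Let $X_1$ be the space of tuples
\[
(x,\ P_1,\mu_1,\dots,P_n,\mu_n,\ s)\in X\times(V\times\cc)^n\times W
\]
such that $\mu_l$ is a simple eigenvalue of $P_l(x)$ and the corresponding eigenlines $L_l$ span $T_xX$. The characteristic polynomial of $P_l(x)$
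has coefficients in $\mathcal O(X\times V)$. So $X_1$ is \'etale over $X\times V^n\times W$. In particular it is smooth over $X$ and has the same
local groups. The symmetric group $\Sn$ acts freely on $X_1$. On $X_1$ the pull-back of $TX$ is $\bigoplus L_l$, and $s$ has components $s_l$.

Let $X'\subset X_1$ be the Zariski open set of points at which those $s_l$ that vanish have independent differentials. We claim that $X'$ is toroidal
for the divisor $\prod s_l=0$. At a point over $x$, let $\nu_x$ be the sum of the lines $L_l$ on which $G_x$ acts nontrivially. The corresponding
$s_l$ vanish at the point. The nontrivial part of the tangent representation of $X_1$ maps isomorphically onto $\nu_x$. Hence, on $X'$, the vanishing
$s_l$ can be completed to a coordinate system by invariant functions. This proves the claim.

At any point of $X_1$, the differentials of the $s_l$ with $L_l\subset\nu_x$ define an equivariant endomorphism $\psi$ of $\nu_x$. Let $\tX\subset X_1$
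be given by these conditions:

\medskip\noindent
(i) for each $l$ we have $|\mu_l-1|<1/2$, and the other eigenvalues of $P_l(x)$ have modulus less than $1/2$;

\medskip\noindent
(ii) the eigenvalues of $\psi-\mathrm{id}$ have modulus less than $1$.

\medskip
The set $\tX$ is invariant under $\Sn$, and it is open. For (ii), note that the local group of a nearby point is one of the finitely many subgroups
$G'\subset G_x$. The endomorphism $\psi$ formed with respect to $G'$ varies continuously on the fixed locus of $G'$. At our point it is the restriction
of $\psi$ to a sum of isotypic components, so it satisfies (ii) there and nearby.

Moreover $\tX\subset X'$. Indeed, by (ii) the $ds_l$ with $L_l\subset\nu_x$ are independent, and they vanish in the directions of $W$. The other $s_l$ have
independent differentials in the directions of $W$, since $W$ maps onto $(T_xX)^{G_x}$.

It remains to study the fibres over $X$. First forget $s$. With the other data fixed, $s\mapsto\psi$ is a linear map from $W$ to the equivariant endomorphisms
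of $\nu_x$. It is onto, as we see by using vector fields that vanish at $x$. The set defined by (ii) is star-shaped about the identity. So forgetting $s$ is a
submersion with contractible fibres onto the space of $(x,P_l,\mu_l)$ satisfying (i).

Now fix $x$. The space of $(P_l,\mu_l)$ is an affine space bundle over the space of the values $P_l(x)$. Move each $P_l(x)$ along a straight line to its spectral
projector onto $L_l$. This preserves (i) and the lines $L_l$. The equivariant projectors onto a given invariant line form an affine space. So, compatibly with
$\Sn$, the fibre has the homotopy type of the space of ordered decompositions of $T_xX$ into $G_x$-invariant lines. Modulo $\Sn$ this is
\[
\prod_\chi GL(T_\chi)/N_\chi ,
\]
where the $T_\chi$ are the isotypic components of $T_xX$ and $N_\chi$ is the normaliser of a maximal torus. Each factor has the complex cohomology of a point,
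since the Weyl group has no invariants of positive degree in the cohomology of a flag manifold. The Vietoris-Begle theorem now yields the following.

\begin{theorem}\label{split}
There are a smooth surjective morphism $X'\to X$ with $X'$ toroidal, an action of a symmetric group $\Sn$ on $X'$ over $X$ preserving the divisor, and an invariant
analytic open subset $\tX\subset X'$, such that pull-back gives isomorphisms
\[
H^*(Y)\cong H^*(\tY)^{\Sn},\qquad H^*_{orb}(X)\cong H^*_{orb}(\tX)^{\Sn}.
\]
\end{theorem}

\subsection{Main Results}

The first isomorphism of theorem \ref{split} respects every term of (\ref{qc}), by (Q2). So the subspace $H^*(Y)$ is closed under $*_t$ in the region of convergence,
and it stays closed along $\gamma$. The second isomorphism respects (\ref{cr}), because sectors, obstruction bundles and Gysin maps commute with smooth base change.
We take $\Sn$-invariants in theorem \ref{tor} and obtain the conjecture.

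\begin{theorem}\label{main}
Let $X$ be a quasi-projective Gorenstein orbifold with abelian local groups, and let $\pi:Y\to X$ be a projective crepant resolution. The quantum corrected product on
$H^*(Y)$ converges near $t=h\log\epsilon$ for small $\epsilon$. It continues analytically along a path to a point $t^0$ at which every $q^d$ is a root of unity, and there
is an isomorphism of graded rings
\[
H^*_{orb}(X)\cong(H^*(Y),*_{t^0}).
\]
\end{theorem}

\begin{corollary}
Let $X$ be a nondegenerate Calabi-Yau hypersurface or complete intersection in a projective simplicial Gorenstein toric variety. Ruan's conjecture holds on the whole
cohomology of every projective crepant resolution of $X$.
\end{corollary}

\noindent\textbf{Proof} Since $X$ is transversal to the torus orbits, its local groups are local groups of the toric variety. \hfill$\Box$

\begin{corollary}
Let $X$ be an abelian Gorenstein orbifold. The quantum corrected cohomology rings of any two projective crepant resolutions of $X$ become isomorphic after continuation to
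suitable roots of unity.
\end{corollary}

\noindent\textbf{Proof} Both become isomorphic to $H^*_{orb}(X)$. \hfill$\Box$

\medskip\noindent\textbf{Remark:} The path comes from a density argument and is not explicit in general. We do not claim that $\Phi$ preserves the Poincar\'e pairings; compare
the role of the hard Lefschetz condition in [11].

\subsection{An Example}

Let $X$ be a generic hypersurface of degree $12$ in $\pp(1,1,1,3,3,3)$. It is a Calabi-Yau fourfold, toroidal for the three coordinate divisors of weight one. Its singular locus is
a plane quartic curve $C$ with transversal type $\cc^3/\zz_3$. Blowing up $C$ gives a crepant resolution $Y$, whose exceptional divisor $i:E\to Y$ is a $\pp^2$-bundle over $C$.

There are two twisted sectors, both copies of $C$, given by $v=(\frac13,\frac13,\frac13)$ and $2v$. Since $C$ has genus $3$, they contribute twelve classes of odd degree. None of
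these comes from the ambient space. The sectors are inverse to each other and have ages $1$ and $2$, so the hard Lefschetz condition fails.

Here $f=y^{e_1}+y^{e_2}+y^{e_3}+ay^v$ and $B=\{a^3\ne-27\}$. From (\ref{mm}) we find
\[
t'(a)=\frac1a\sum_{m\ge0}\frac{(3m)!}{(m!)^3}\Big(\frac{-1}{a^3}\Big)^m
=\frac1a\;{}_2F_1\Big(\frac13,\frac23;1;-\frac{27}{a^3}\Big).
\]
We let $a$ decrease to $0$ along the positive real axis. Euler's integral shows that $t'(a)>0$, and the asymptotic formula for ${}_2F_1$ gives
\[
\kappa:=t'(0)=\frac{\Gamma(1/3)}{3\,\Gamma(2/3)^2}.
\]
In the definition of a good point, the condition for $p=1$ is $t'(a)\ne0$. The conditions for $p=0$ and $p\ge2$ hold everywhere, since $\bar I(1)$ has constant term $1$ and $\bar I$
is a horizontal isomorphism. So the whole path is good. The number $t(0)$ is real, and it lies in $2\pi i\qq$ by lemma \ref{roots}. Hence $t^0=0$ and $q=1$.

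For $\alpha\in H^*(C)$ the isomorphism is
\[
\Phi(\alpha\mathbf 1_v)=\kappa\,i_*\pi^*\alpha,\qquad
\Phi(\alpha\mathbf 1_{2v})=\kappa^2\,E*_{t^0}i_*\pi^*\alpha .
\]
Let $H$ be the class of $\mathcal O(1)$. In the orbifold ring $\mathbf 1_v^3=H^3$, and $\int_XH^4=4/9$. Therefore
\[
\int_Y(E*_{t^0}E*_{t^0}E)\cup\pi^*H=\frac{4}{9\kappa^3}
=12\,\frac{\Gamma(2/3)^6}{\Gamma(1/3)^3},
\]
whereas the classical intersection number $E^3\cdot\pi^*H$ is $12$.

\section*{Bibliography}

\begingroup
\setlength{\parindent}{0pt}
\setlength{\parskip}{6pt}

[1] D.~Abramovich and J.~Wise, \emph{Birational invariance in logarithmic Gromov-Witten theory}, Compos. Math. \textbf{154} (2018).

[2] Y.~Andr\'e, \emph{Mumford-Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992).

[3] V.~Batyrev, \emph{Variations of the mixed Hodge structure of affine hypersurfaces in algebraic tori}, Duke Math. J. \textbf{69} (1993).

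[4] S.~Boissi\`ere, \'E.~Mann and F.~Perroni, \emph{The cohomological crepant resolution conjecture for $\pp(1,3,4,4)$}, Internat. J. Math. \textbf{20} (2009).

[5] L.~Borisov, L.~Chen and G.~Smith, \emph{The orbifold Chow ring of toric Deligne-Mumford stacks}, J. Amer. Math. Soc. \textbf{18} (2005).

[6] L.~Borisov and R.~P.~Horja, \emph{On the better behaved version of the GKZ hypergeometric system}, Math. Ann. \textbf{357} (2013).

[7] B.~Chen and S.~Hu, \emph{A deRham model for Chen-Ruan cohomology ring of abelian orbifolds}, Math. Ann. \textbf{336} (2006).

[8] W.~Chen and Y.~Ruan, \emph{A new cohomology theory of orbifold}, Comm. Math. Phys. \textbf{248} (2004).

[9] T.~Coates, A.~Corti, H.~Iritani and H.-H.~Tseng, \emph{A mirror theorem for toric stacks}, Compos. Math. \textbf{151} (2015).

[10] T.~Coates, H.~Iritani and Y.~Jiang, \emph{The crepant transformation conjecture for toric complete intersections}, Adv. Math. \textbf{329} (2018).

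[11] T.~Coates, H.~Iritani and H.-H.~Tseng, \emph{Wall-crossings in toric Gromov-Witten theory I: crepant examples}, Geom. Topol. \textbf{13} (2009).

[12] T.~Coates and Y.~Ruan, \emph{Quantum cohomology and crepant resolutions: a conjecture}, Ann. Inst. Fourier \textbf{63} (2013).

[13] C.~Doran and M.~Kerr, \emph{Algebraic K-theory of toric hypersurfaces}, Commun. Number Theory Phys. \textbf{5} (2011).

[14] B.~Fantechi and L.~G\"ottsche, \emph{Orbifold cohomology for global quotients}, Duke Math. J. \textbf{117} (2003).

[15] Z.~Gao and B.~Klingler, \emph{The Ax-Schanuel conjecture for variations of mixed Hodge structures}, Math. Ann. \textbf{388} (2024).

[16] A.~Givental, \emph{A mirror theorem for toric complete intersections}, Progr. Math. \textbf{160}, Birkh\"auser, 1998.

[17] J.-P.~Jouanolou, \emph{Une suite exacte de Mayer-Vietoris en K-th\'eorie alg\'ebrique}, Lecture Notes in Math. \textbf{341}, Springer, 1973.

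[18] M.~Kashiwara and P.~Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.

[19] G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal Embeddings I}, Lecture Notes in Math. \textbf{339}, Springer, 1973.

[20] A.~Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.

[21] Y.~Konishi and S.~Minabe, \emph{Local B-model and mixed Hodge structure}, Adv. Theor. Math. Phys. \textbf{14} (2010).

[22] Y.-P.~Lee, H.-W.~Lin and C.-L.~Wang, \emph{Invariance of quantum rings under ordinary flops I}, Algebr. Geom. \textbf{3} (2016).

[23] W.-P.~Li and Z.~Qin, \emph{The cohomological crepant resolution conjecture for the Hilbert-Chow morphisms}, J. Differential Geom. \textbf{104} (2016).

[24] F.~Perroni, \emph{Chen-Ruan cohomology of ADE singularities}, Internat. J. Math. \textbf{18} (2007).

[25] M.~Poddar, \emph{Orbifold Hodge numbers of Calabi-Yau hypersurfaces}, Pacific J. Math. \textbf{208} (2003).

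[26] Y.~Ruan, \emph{The cohomology ring of crepant resolutions of orbifolds}, Contemp. Math. \textbf{403}, AMS, 2006.

[27] J.~Steenbrink and S.~Zucker, \emph{Variation of mixed Hodge structure I}, Invent. Math. \textbf{80} (1985).

[28] J.~Stienstra, \emph{Resonant hypergeometric systems and mirror symmetry}, in Integrable Systems and Algebraic Geometry, World Scientific, 1998.

\endgroup

\end{document}
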